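\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Cyc}{\mathcal{Z}}
\newcommand{\Rch}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{Riemannian manifolds that are hard to sweep out\\ by small cycles of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

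\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n\ge3$. For each $L>0$ we give $M$ a metric of diameter and volume at most $1$ in which every homotopically nontrivial family of $k$-cycles has a member of mass greater than $L$. One metric works for all $1\le k\le n-1$, with integer or mod $2$ coefficients. Hence no Almgren--Pitts width of $M$ is bounded by a function of diameter and volume. This extends a theorem of Alshawa and Cheng about disks of closed curves in the $3$-sphere.

We also show that, for suitable such metrics, every continuous map $M\to\R^{n-k}$ has a fiber whose $k$-dimensional Hausdorff measure exceeds $L$. For the $3$-torus and $k=1$, this disproves a conjecture formulated by Guth.
\end{abstract}

\section{Introduction}

Can a Riemannian manifold of small volume and small diameter be swept out by short curves? The question arises from M.~Gromov's problem of bounding the length of the shortest closed geodesic in terms of volume \cite{Gro}, because min-max methods turn efficient sweepouts into short geodesics or geodesic nets.

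Take the $3$-sphere, with its standard decomposition into a disk's worth of round circles. O.~Alshawa and H.\,Y.~Cheng \cite{AC} built Riemannian $3$-spheres $M$ of diameter and volume at most $1$ such that every map $S^3\to M$ of nonzero degree sends one of these circles to a long curve. Their proof applies the Jordan curve theorem to $2$-spheres made out of the circles. It leaves open whether efficient sweepouts exist once we allow other parameter spaces, or let the curves split and merge as $1$-cycles.

We prove that they need not exist, on any manifold of dimension at least $3$, and for cycles of any dimension. Let $\Cyc_k(M;G)$ be the space of $k$-cycles with coefficients in $G$, with the flat topology.

\begin{theorem}[Main result]\label{thm:main}
Let $M$ be a closed connected smooth manifold of dimension $n\ge3$, and let $L>0$. There is a Riemannian metric on $M$ of diameter and volume at most $1$ with the following property. Let $1\le k\le n-1$, let $G$ be $\Z$ or $\Z_2$, and let $P$ be a finite connected simplicial complex. Then every continuous map $f:P\to\Cyc_k(M;G)$ whose values all have mass at most $L$ is homotopic to a constant map in $\Cyc_k(M;G)$.
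\end{theorem}

\begin{remark}
The hypothesis $n\ge3$ is necessary. F.~Balacheff and S.~Sabourau \cite{BS} showed that a closed surface can be swept out by $1$-cycles of length at most $C\sqrt{(\text{genus}+1)\cdot\text{area}}$.
\end{remark}

The rest of this Introduction describes the consequences for three kinds of sweepouts and relates them to earlier work.

\subsection{Min-max theory for sweepouts by cycles}

Suppose that $M$ is orientable or that $G=\Z_2$, and let $\iota\in H^{n-k}(\Cyc_k(M;G);G)$ be the fundamental cohomology class. The Almgren--Pitts \emph{$p$-width} is
\[
\width_p^k(M;G)=\inf_{f^*(\iota^p)\ne0}\ \sup_{x\in P}\M(f(x)),
\]
where $\M$ is mass and $f:P\to\Cyc_k(M;G)$ ranges over continuous maps from finite complexes. If $f$ is null-homotopic on each component of $P$, then $f^*\iota=0$. So Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:width}
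The metric of Theorem~\ref{thm:main} satisfies $\width_p^k(M;G)\ge L$ for all $p\ge1$ and $1\le k\le n-1$.
\end{corollary}

The case $M=S^3$, $k=1$ was put forward as a goal in \cite[Section~1.3]{AC}. Theorem~\ref{thm:main} applies equally to families that sweep out a homology class of $M$ other than the fundamental class.

Widths are bounded in terms of volume for Euclidean domains, by work of L.~Guth \cite{Gu07}, and in codimension one when the Ricci curvature is nonnegative \cite{GAL,Sab}. For general metrics, such bounds were known to fail in codimension one: see the $3$-spheres of P.~Papasoglu and E.~Swenson \cite{PS}, and also \cite{BI,GAZ,Gu10}. In codimension two, M.~Fr\k{a}czyk and B.~Lowe \cite{FL} and U.~Bader and R.~Sauer \cite{BaS} proved waist inequalities that are linear in the volume for families of manifolds with Kazhdan fundamental groups. J.~Zung \cite{Zun} used expanders to construct $3$-manifolds of large width over $\R^2$. In these codimension-two results the topology of the manifold varies, whereas our manifold is fixed and arbitrary.

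\subsection{Min-max theory for sweepouts by free loops}

Let $\Lambda M$ be the free loop space and $\Lambda^0M$ the space of constant loops.

\begin{corollary}\label{cor:loops}
For each $L>0$ there is a Riemannian $3$-sphere $M$ of diameter and volume at most $1$ with the following property. If $(X,X_0)$ is a finite simplicial pair and $f:(X,X_0)\to(\Lambda M,\Lambda^0M)$ is nonzero on integral homology in some degree, then some loop $f(x)$ is longer than $L$.
\end{corollary}

The main theorem of \cite{AC} is the case $(X,X_0)=(D^2,\partial D^2)$. Our results do not settle Gromov's problem itself, since a short closed geodesic need not come from a sweepout.

\subsection{Min-max theory for sweepouts by slicing}

A manifold can also be swept out by the fibers of a map. Guth \cite[Section~7]{Gu10} formulated the conjecture that every Riemannian $3$-torus has a map to $\R^2$ whose fibers have length at most $C\vol^{1/3}$. This, and the analogous question for $k$-dimensional fibers whenever $k\le n-2$, are listed as open in \cite[Section~1.4]{AC}. We answer them in the negative, assuming only continuity of the map.

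\begin{theorem}\label{thm:waist}
The metric in Theorem~\ref{thm:main} can be chosen so that, for each $1\le k\le n-1$, every continuous map $M\to\R^{n-k}$ has a fiber of $k$-dimensional Hausdorff measure greater than $L$.
\end{theorem}

In contrast, A.~Nabutovsky, R.~Rotman and Sabourau \cite{NRS} found sweepouts by $1$-cycles in which each \emph{connected component} has length at most $c_n\vol^{1/n}$. By Corollary~\ref{cor:width}, their bound cannot be extended to the total length.

\subsection{Comparing our construction to earlier ones}

The spheres of \cite{AC}, like the examples of \cite{BI,GAZ}, contain a few linked solid tori that are large in two directions and thin in the third. We instead fill most of $M$ with tiny cubes. Each cube carries a very large metric pulled back from a complex of dimension $n-1$, so it has almost no volume. Saving volume by pulling back metrics from complexes with large cells of lower dimension is an idea from the theory of systolic freedom \cite{BK,BKS}.

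To reduce the diameter afterwards, we adapt the tree-shaped disks of S.~Frankel and M.~Katz \cite{FK} and the counting argument that Y.~Liokumovich used for such surfaces \cite{Lio}. Those surfaces are also an ingredient of \cite{AC}.

\section{The Construction of our Metrics}\label{sec:construction}

\subsection{Conventions}

Fix a background metric $g_0$ on $M$. Throughout, $1\le k\le n-1$ and $G\in\{\Z,\Z_2\}$. Chains are compactly supported rectifiable $G$-chains of finite mass. We write $\M_g(c)$ for mass, $\|c\|_g$ for the mass measure, and $c\res A$ for the restriction to a Borel set. Without a subscript, the metric is $g_0$ on $M$ and the Euclidean metric elsewhere. For a cycle $z$ in $M$ put
\[
\Fill(z)=\inf\{\M(b):\partial b=z\}\in[0,\infty].
\]
The distance $\Fill(z-z')$ induces the flat topology. We use the following standard facts \cite[\S\S4.1--4.4]{Fed}, \cite{Fle}.

\begin{itemize}
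\item[(F1)] The $k$-cycles of mass at most $L$ form a compact set. The mass in an open set is lower semicontinuous.
\item[(F2)] A cycle $z$ in $M$ of positive dimension and sufficiently small mass has $\Fill(z)\le C\M(z)$. In particular, an $n$-cycle of small mass is zero.
\item[(F3)] A $j$-chain in $\R^j$ or in the torus $T^j$ is an integrable $G$-valued function, and its mass is the $L^1$ norm. It is a cycle only if it is constant, which in $\R^j$ means zero. Chains of dimension greater than $j$ in a $j$-manifold vanish.
\item[(F4)] Let $T$ be a subcomplex of a Euclidean simplex $\Delta$. If a $k$-chain $e$ in $\Delta$ has sufficiently small mass and $\partial e$ is a chain in $T$, then there is a chain $e'$ in $T$ with $\partial e'=\partial e$ and $\M(e')\le C\M(e)$.
\end{itemize}
Fact (F4) is the relative isoperimetric inequality. It follows by deforming $e$ into the union of $T$ and the $k$-skeleton, since the result is too small to cover any $k$-simplex outside $T$.

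Suppose that $z-z'=\partial b$ for $k$-cycles $z,z'$, and let $\rho$ and $u$ be Lipschitz maps to $\R$ and $\R^k$. By (F3), $u_\#(b\res\{\rho\le t\})=0$. So $u_\#((z-z')\res\{\rho\le t\})$ is, up to sign, the image of the slice of $b$ at level $t$. The slicing inequality gives
\begin{equation}\label{eq:slice}
\int\M\bigl(u_\#((z-z')\res\{\rho\le t\})\bigr)\,dt\le\Lip(u)^k\Lip(\rho)\,\M(b).
\end{equation}

Our metrics will be obtained by \emph{smoothing} degenerate ones. Let $\g\le Bg_0$ be a field of nonnegative quadratic forms that is smooth outside a closed null set $S$. Take smooth functions $0\le\beta_i\le1$ that equal $1$ near $S$ and vanish outside its $1/i$-neighborhood. The smooth metrics
\[
(1-\beta_i)\g+(B\beta_i+1/i)g_0
\]
are uniformly bounded. Off $S$, they dominate $\g$ and converge to it. So their volumes converge to the volume of $\g$, and the same holds for the length of any path that spends zero time in $S$. A Lipschitz map whose pullback metric is at most $\g$ almost everywhere on an open set is locally $1$-Lipschitz there for each of these metrics.

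\subsection{A cube with no volume}

Let $I=[0,1]$, and let $q:I^n\to T^n$ identify opposite faces. Choose a fine periodic triangulation, so that $q$ is a simplicial map of simplicial complexes. Regard $T^n$ as a subcomplex of the Euclidean simplex $\Delta$ spanned by its vertices.

\begin{lemma}\label{lem:cube}
There is a piecewise linear map $v$ from $I^n$ to the $(n-1)$-skeleton of $\Delta$ such that $v=q$ on $\partial I^n$.
\end{lemma}

\begin{proof}
The map $q$ sends the sphere $\partial I^n$ into the $(n-1)$-skeleton. It sends the fundamental cycle of this sphere to the zero chain, because opposite faces cancel. The skeleton is $(n-2)$-connected and $n-1\ge2$, so $q|_{\partial I^n}$ is null-homotopic in it by the Hurewicz theorem. Extend over $I^n$ and apply relative simplicial approximation.
\end{proof}

For a $k$-element set $J\subset\{1,\dots,n\}$, let $\pi_J:\R^n\to\R^k$ be the coordinate projection. The key property of $v$ is that a relative cycle with small image under $v$ has nearly constant projections.

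\begin{lemma}\label{lem:quantized}
There are $\varepsilon_0,C>0$, depending only on $n$, such that the following hold for every $k$-chain $c$ in $I^n$ and every $J$.
\begin{enumerate}
\item If $\partial c$ is a chain in $\partial I^n$ and $\M(v_\#c)\le\varepsilon_0$, then $\|\pi_{J\#}c-a\|_{L^1(I^k)}\le C\M(v_\#c)$ for some $a\in G$.
\item If $c$ is supported in $\partial I^n$, then $\M(\pi_{J\#}c)\le C\M(v_\#c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify integrable functions on $I^k$ and on $T^k$. Then $\pi_{J\#}c$ is the image of $q_\#c$ under the coordinate projection $T^n\to T^k$. In case (2) we have $q_\#c=v_\#c$, and the claim follows.

In case (1) we have $\partial v_\#c=\partial q_\#c$. By (F4), there is a chain $e'$ in $T^n$ with this boundary and with $\M(e')\le C\M(v_\#c)$. The cycle $q_\#c-e'$ projects to a constant function on $T^k$, by (F3).
\end{proof}

\subsection{Metrics of small volume}\label{sec:smallvolume}

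Fix a smooth triangulation of $M$, and let $U$ be the union of its open $n$-simplices. Identify $U$ with a disjoint union of open simplices in $\R^n$, so that $g_0$ is uniformly comparable to the Euclidean metric on $U$. Here and in Section~\ref{sec:volume}, $C$ denotes constants that depend only on these choices.

Let $0<\eta<1/4$. Choose a finite union $K\subset U$ of closed cubes from a grid, with $\vol_{g_0}(M\setminus K)<\eta$. Subdivide them into cubes of side $s<1$, which we call \emph{cells}. Later we let $s\to0$ with $\eta$ and $K$ fixed. For a cell $Q$ and $0\le t\le3$, let $Q(t)$ be the concentric closed cube of side $(1-t\eta)s$. Thus
\[
Q\supset Q(1)\supset Q(2)\supset Q(3).
\]
Let $p_Q:Q\to Q(3)$ be the nearest point projection, and let $\bar p_Q:Q\to I^n$ be its composition with the homothety $Q(3)\to I^n$. Interiors are denoted by $^\circ$.

Put $E=M\setminus\bigcup_QQ(2)^\circ$. Define $\g$ to be $g_0$ on $E$. On $Q(2)^\circ$, define it to be $s^{-2n}$ times the pullback of the Euclidean metric by $v\circ\bar p_Q$. This pullback has rank less than $n$, so the volume of $\g$ is $\vol_{g_0}(E)\le C\eta$. Smoothing gives a Riemannian metric $g=g_{\eta,s}$ such that
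\begin{equation}\label{eq:metric}
\vol(g)\le C\eta,\qquad g\ge g_0\text{ on }E,\qquad v\circ\bar p_Q\text{ is locally $s^n$-Lipschitz on }(Q(2)^\circ,g).
\end{equation}

We also need two maps $M\to M$. On each cell, choose $0\le\beta\le1$ equal to $1$ on $Q(2)$ and to $0$ outside $Q(1)$, with Lipschitz constant at most $2/(\eta s)$. Let $x_Q$ be the center of $Q$. For $x\in Q$ put
\[
\kappa(x)=x+\beta(x)(x_Q-x),\qquad \chi(x)=x+\beta(x)(p_Q(x)-x),
\]
and extend both maps by the identity. Both send each $Q(1)$ into itself, fix all other points, and are Lipschitz homotopic to the identity. The map $\kappa$ collapses each $Q(2)$ to a point, and $\Lip(\kappa)\le C/\eta$ for $g_0$. The map $\chi$ equals $p_Q$ on $Q(2)$. Since $|p_Q(x)-x|\le C\eta s$, we have $\Lip(\chi)\le C$, independently of $\eta$ and $s$.

\subsection{Metrics of small diameter}\label{sec:smalldiameter}

Now let $g$ be any metric on $M$, and let $H\ge1$ be an integer. Choose a smooth embedded closed curve $\gamma$ of integer length $m\ge3$ that comes within distance $1$ of every point. Identify $\gamma$ with $\R/m\Z$ by arclength. Put $\rho=\dist(\cdot,\gamma)/r_0$, with $r_0$ so small that $\{\rho\le3\}$ is a tubular neighborhood, and let $\theta$ be its projection to $\gamma$.

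Define $\psi:M\to M$ as follows. It equals $\theta$ on $\{\rho\le2\}$, it moves points radially by $\rho\mapsto3(\rho-2)$ on $\{2\le\rho\le3\}$, and it is the identity elsewhere. It is Lipschitz homotopic to the identity.

Next we define a surface $W$ in the cylinder $\gamma\times[0,2]$. For each $i\in\Z/m\Z$, place $2^H+1$ equally spaced points on the lower semicircle with diameter $[i,i+1]\times\{1\}$, including its endpoints. Let $T_i$ be their convex hull. Triangulate $T_i$ by repeatedly bisecting arcs, so that the dual graph is the complete binary tree with $2^H-1$ vertices. Set
\[
W_i=T_i\cup([i,i+1]\times[1,2]),\qquad W=\bigcup_iW_i .
\]
Let $\sigma$ be the quadratic form on the cylinder that is $d\theta^2+d\rho^2$ on $\gamma\times[1,2]$, is the constant form making each triangle equilateral of side $1$, and is zero outside $W$.

Write $\Pi=(\theta,\rho)$. Define $\g$ to be $\psi^*g$ on $\{\rho>2\}$ and $\Pi^*\sigma$ on $\{\rho<2\}$. Its singular set $S$ consists of $\{\rho=2\}$, $\{\rho=3\}$, and the preimages of the edges of the triangles. Since $\Pi^*\sigma$ has rank at most $2<n$, the volume of $\g$ is $\vol(g)$.

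Every point off $S$ can be joined to $\gamma$ by a path of $\g$-length at most $1+\sqrt2$ that meets $S$ in a finite set. Indeed, a point with $\rho>2$ reaches $\{\rho=2\}$ within length $1$. A point over $W$ reaches the preimage of a vertex of some $T_i$ within length $\sqrt2$. From there, or from any point with $\rho<2$ not over $W$, the radial path to $\gamma$ has length zero. The curve $\gamma$ also has length zero. Apply this to a finite net off $S$ that is fine for the common upper bound of the smoothings. We obtain a smoothing $g_H$ with
\begin{equation}\label{eq:diam}
\diam(g_H)\le6,\qquad \vol(g_H)\le2\vol(g).
\end{equation}
For $g_H$, the map $\psi$ to $(M,g)$ is locally $1$-Lipschitz on $\{\rho>1\}$, and the map $\Pi$ to $(W,\sigma)$ is locally $1$-Lipschitz on $\Pi^{-1}(W^\circ)$.

\section{Plan of the Proof of Theorem~\ref{thm:main}}

Our metrics have many shortcuts, so a cycle of small mass can be large for $g_0$. We will show that a cycle cannot gain from the shortcuts if it is connected to zero through cycles of bounded mass. Define
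\[
\Rch_k(g,L)=\text{the connected component of $0$ in }\{z\in\Cyc_k(M;G):\M_g(z)\le L\},
\]
and call its elements \emph{reachable}. Both theorems will follow from the next statement.

\begin{proposition}\label{prop:key}
For all $L,\delta>0$ there are a metric $g$ of diameter and volume at most $1$ and a map $\varphi:M\to M$, Lipschitz homotopic to the identity, such that $\Fill(\varphi_\#z)<\delta$ for all $k$, $G$ and $z\in\Rch_k(g,L)$.
\end{proposition}

The proof has three steps. First, Lemma~\ref{lem:quantized} assigns to each cycle of bounded $g_{\eta,s}$-mass a ``flux'' $a\in G$ through each cell in each coordinate direction. The flux is locally constant, so it is zero for reachable cycles.

Second, collapsing the cubes $Q(2)$ by $\kappa$ may multiply mass by $C\eta^{-k}$. When all fluxes vanish, the extra mass cancels in projections, and it disappears in the limit $s\to0$. The resulting bound is independent of $\eta$, while the volume is at most $C\eta$.

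Third, a reachable $1$-cycle cannot move all the way across a polygon $T_i$, because a large binary tree cannot be traversed by small cuts. This lets us pass from $g$ to $g_H$.

To deduce Theorem~\ref{thm:main} we will use the following consequence of known results.

\begin{lemma}\label{lem:small}
There is $\delta>0$, depending only on $(M,g_0)$, such that every continuous map $f$ from a finite complex $P$ to $\Cyc_k(M;G)$ with bounded mass and with $\Fill(f(x))<\delta$ for all $x$ is null-homotopic.
\end{lemma}

\begin{proof}
By \cite[Theorem~2.3(2)]{GL}, two maps of bounded mass from a finite $p$-dimensional complex to $\Cyc_k(M;G)$ are homotopic if their flat distance is everywhere less than a constant $\varepsilon(M,p)>0$. Take $\delta$ below these constants for all $k$, both $G$, and $p\le n$. Then $f$ is homotopic to zero on the $n$-skeleton of $P$. By the Almgren isomorphism theorem \cite{Alm,GL}, $\pi_j(\Cyc_k(M;G))\cong H_{k+j}(M;G)=0$ for $j>n$. So the null-homotopy extends over the remaining cells.
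\end{proof}

\section{Main Result}

\subsection{Reducing the volume}\label{sec:volume}

We begin by showing that reachable cycles have no flux.

\begin{lemma}\label{lem:flux}
Let $g=g_{\eta,s}$ with $s$ sufficiently small. For every $z\in\Rch_k(g,1)$, every cell $Q$ and every $J$,
\[
\M\bigl(\pi_{J\#}((\kappa_\#z)\res Q^\circ)\bigr)\le C\|z\|_g(Q^\circ)+Cs^{n+1}.
\]
\end{lemma}

\begin{proof}
First let $z$ be any cycle with $\M_g(z)\le1$. For $2<t<3$ put
\[
c_t=\bar p_{Q\#}(z\res Q(t)),\qquad h_t=\pi_{J\#}c_t .
\]
The map $\bar p_Q$ sends $Q\setminus Q(3)$ into $\partial I^n$. Hence $\partial c_t$ is a chain in $\partial I^n$ for almost every $t$, and each difference $c_t-c_{t'}$ is supported in $\partial I^n$. By \eqref{eq:metric}, both $v_\#c_t$ and $v_\#(c_t-c_{t'})$ have mass at most $s^n$.

For small $s$, Lemma~\ref{lem:quantized}(1) puts almost every $h_t$ within $Cs^n$ of a constant in $L^1(I^k)$. Lemma~\ref{lem:quantized}(2) gives $\|h_t-h_{t'}\|_{L^1}\le Cs^n$. Distinct constants are at distance at least $1$. So there is a single $a(z)\in G$ with
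\[
\|h_t-a(z)\|_{L^1}\le Cs^n\quad\text{for almost every }t\in(2,3).
\]

The function $z\mapsto\int_2^3\|h_t\|_{L^1}\,dt$ is continuous in the flat topology, by \eqref{eq:slice}. It is at most $Cs^n$ when $a(z)=0$, and at least $1-Cs^n$ otherwise. So for small $s$ we have $a=0$ on the connected set $\Rch_k(g,1)$. For $z$ in this set, let $t\downarrow2$ and undo the homothety to obtain
\begin{equation}\label{eq:noflux}
\M\bigl((\pi_Jp_Q)_\#(z\res Q(2)^\circ)\bigr)\le Cs^{n+k}.
\end{equation}

Write $z_Q=z\res Q^\circ$, so that $(\kappa_\#z)\res Q^\circ=\kappa_\#z_Q$. Since $\kappa$ and $\chi$ are the identity near $\partial Q$, the chain $\kappa_\#z_Q-\chi_\#z_Q$ is a cycle in $Q$. Its projection to $\R^k$ is zero by (F3). Therefore
\[
\pi_{J\#}\kappa_\#z_Q=(\pi_J\chi)_\#(z_Q\res E)+(\pi_Jp_Q)_\#(z\res Q(2)^\circ).
\]
The first term has mass at most $C\|z\|_g(Q^\circ)$, because $\Lip(\chi)\le C$ and $g\ge g_0$ on $E$. The second is bounded by \eqref{eq:noflux}.
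\end{proof}

Since $\kappa$ is constant on each $Q(2)$, we have $\kappa_\#z=\kappa_\#(z\res E)$. This gives the crude bound
\begin{equation}\label{eq:crude}
\M(\kappa_\#z)\le C\eta^{-k}\M_g(z),
\end{equation}
which is uniform in $s$. We now remove the dependence on $\eta$ by passing to a limit.

\begin{lemma}\label{lem:limit}
Fix $\eta$ and $0<\ell\le1$. Let $s_i\to0$, put $g_i=g_{\eta,s_i}$, and let $\kappa_i$ be the corresponding collapsing maps. If $z_i\in\Rch_k(g_i,\ell)$ and $w_i=\kappa_{i\#}z_i$ converges to $w$, then $\M(w)\le C_1\ell$. The constant $C_1$ does not depend on $\eta$ or $\ell$.
\end{lemma}

\begin{proof}
Pass to a subsequence such that $w_i-w=\partial b_i$ with $\sum\M(b_i)<\infty$, and such that the measures $\|z_i\|_{g_i}$ and $\|w_i\|$ converge weakly to finite measures $\mu$ and $\nu$. This is possible by \eqref{eq:crude}, and $\mu(M)\le\ell$. On the open set $M\setminus K$ we have $w_i=z_i$ and $g_i\ge g_0$. So $\|w\|(M\setminus K)\le\ell$ by (F1), and it remains to bound $\|w\|(U)$.

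Fix $x\in U$ and consider the closed Euclidean balls $B=B(x,r)\subset U$. For almost every $r$ we have $\nu(\partial B)=0$ and, by \eqref{eq:slice},
\[
\pi_{J\#}(w_i\res B)\longrightarrow\pi_{J\#}(w\res B)\quad\text{in }L^1\text{, for each }J.
\]
For such a ball, split $w_i\res B$ into three parts.
\begin{itemize}
\item The part outside all open cells. Here $w_i=z_i$ and $g_i\ge g_0$.
\item The part in the open cells contained in $B$. There are at most $Cs_i^{-n}$ of these, and Lemma~\ref{lem:flux} applies to each.
\item The rest. It lies within $\sqrt n\,s_i$ of $\partial B$, so its mass tends to zero.
\end{itemize}
Adding the three estimates gives $\M(\pi_{J\#}(w_i\res B))\le C\|z_i\|_{g_i}(B)+Cs_i+o(1)$. Since $B$ is closed, in the limit
\begin{equation}\label{eq:ball}
\M(\pi_{J\#}(w\res B))\le C\mu(B).
\end{equation}

The cycle $w$ is rectifiable, by \eqref{eq:crude} and (F1). So for $\|w\|$-almost every $x\in U$ there are a $k$-dimensional $C^1$ submanifold $\Sigma\ni x$ and a nonzero $a\in G$ with $\|w-a\Sigma\|(B(x,r))=o(r^k)$. Choose $J$ so that $\pi_J$ has Jacobian at least $\binom nk^{-1/2}$ on $T_x\Sigma$. Then $\pi_J$ is injective on $\Sigma$ near $x$. Hence $\|w\|(B)\le C\M(\pi_{J\#}(w\res B))$ for all small $r$.

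Together with \eqref{eq:ball}, this shows that $\|w\|$-almost every point of $U$ is the center of arbitrarily small closed balls with $\|w\|(B)\le C\mu(B)$. By the Vitali--Besicovitch theorem, countably many disjoint balls of this kind cover $\|w\|$-almost all of $U$. Thus $\|w\|(U)\le C\ell$.
\end{proof}

This proves Proposition~\ref{prop:key} apart from the diameter bound.

\begin{lemma}\label{lem:volume}
For all $L,\delta>0$ there are a metric $g$ with $\vol(g)\le1/2$ and a map $\kappa$, Lipschitz homotopic to the identity, such that $\Fill(\kappa_\#z)<\delta$ for all $k$, $G$ and $z\in\Rch_k(g,L)$.
\end{lemma}

\begin{proof}
By (F2), choose $\ell\le1$ so that every cycle of mass at most $C_1\ell$ has $\Fill<\delta$. Put $\lambda=\max(1,L/\ell)$. By \eqref{eq:metric}, we can choose $\eta$ so that $\lambda^n\vol(g_{\eta,s})\le1/2$ for all $s$.

We claim that, for small $s$, every $z\in\Rch_k(g_{\eta,s},\ell)$ has $\Fill(\kappa_\#z)<\delta$. Otherwise there are counterexamples $z_i$ with $s_i\to0$ and with the same $k$ and $G$. By \eqref{eq:crude} and (F1), a subsequence of $w_i=\kappa_{i\#}z_i$ converges to some $w$. Lemma~\ref{lem:limit} gives $\Fill(w)<\delta$. Then $\Fill(w_i)<\delta$ for large $i$ in the subsequence, a contradiction.

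Take $g=\lambda^2g_{\eta,s}$ for such an $s$. Then $\Rch_k(g,L)\subset\Rch_k(g_{\eta,s},\ell)$.
\end{proof}

\subsection{Reducing the diameter}

In the next lemma it is essential that $H$ and $L'$ do not depend on $g$.

\begin{lemma}\label{lem:diameter}
For every $L>0$ there are $H$ and $L'$ such that, for every metric $g$ on $M$, the metric $g_H$ and the map $\psi$ of Section~\ref{sec:smalldiameter} satisfy $\psi_\#\Rch_k(g_H,L)\subset\Rch_k(g,L')$ for all $k$ and $G$.
\end{lemma}

\begin{proof}
The map $\psi_\#$ is continuous and fixes $0$. So it suffices to bound $\M_g(\psi_\#z)$ for $z\in\Rch_k(g_H,L)$. For $1<t<2$,
\begin{equation}\label{eq:split}
\psi_\#z=\psi_\#(z\res\{\rho>t\})+\theta_\#(z\res\{\rho\le t\}).
\end{equation}
The first term has $g$-mass at most $L$. The second is a $k$-chain in the curve $\gamma$, so it vanishes if $k\ge2$. From now on let $k=1$.

Collapse the top circle of $\gamma\times[0,2]$ to a point, and view the result as a round disk in $\R^2$. Then $\Pi$ extends to a Lipschitz map $M\to\R^2$ that is constant on $\{\rho\ge2\}$. The cycle $\Pi_\#z$ bounds a unique $2$-chain $h_z$ in $\R^2$. This is a $G$-valued function supported in the disk. If $z-z'=\partial b$ then $h_z-h_{z'}=\Pi_\#b$, so $h_z$ depends continuously on $z$ in $L^1$.

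The boundary of $h_z\res\{\rho\le t\}$ consists of $\Pi_\#(z\res\{\rho\le t\})$ and the slice of $h_z$ at level $t$. Its image under $\theta$ is zero by (F3). So for almost every $t$, the second term of \eqref{eq:split} is the function $\pm h_z(\cdot,t)$ on $\gamma$. Averaging over $t$ gives
\begin{equation}\label{eq:average}
\M_g(\psi_\#z)\le L+\int_{\gamma\times[1,2]}|h_z|\,d\theta\,d\rho .
\end{equation}
The chain $\partial h_z=\Pi_\#z$ has $\sigma$-mass at most $L$ in $W^\circ$. Hence the integer-valued function $|h_z|$ has total variation at most $L$ in $(W^\circ,\sigma)$, and the set $\Omega_z=\{h_z\ne0\}$ has perimeter at most $L$ there.

\medskip
\emph{Claim. If $H$ is large in terms of $L$, then for every $z\in\Rch_1(g_H,L)$ each $T_i$ contains a triangle of which $\Omega_z$ covers less than half.}
\medskip

For a triangle $\tau$ of $T_i$, let $x_\tau$ be the fraction of its area covered by $\Omega_z$. The sum $\alpha(z)=\sum_\tau x_\tau$ is a continuous function of $z$, because $G$ is discrete. Call $\tau$ \emph{heavy} if $x_\tau>1/2$, and let $N(z)$ be the number of heavy triangles. There is an integer $A$, depending only on $L$, with the following two properties.
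\begin{itemize}
\item $|\alpha(z)-N(z)|\le\sum_\tau\min(x_\tau,1-x_\tau)\le A$. This is the relative isoperimetric inequality in each equilateral triangle.
\item At most $A$ edges of the dual tree join a heavy triangle to one that is not heavy. Indeed, $\Omega_z$ covers between $1/4$ and $3/4$ of the rhombus formed by such a pair, so its perimeter in the rhombus is bounded below. Each triangle lies in at most three rhombi.
\end{itemize}
By the second property, the indicator function of the heavy triangles is a signed sum of at most $A+1$ indicator functions of subtrees: one for the subtree below each such edge, and possibly one for the whole tree. So $N(z)$ is a sum of at most $A+1$ numbers $\pm(2^j-1)$ with $1\le j\le H$. It therefore takes at most $(2H+1)^{A+1}$ values.

By the first property, the values of $\alpha$ lie in a set of measure at most $2A(2H+1)^{A+1}$. Since $\Rch_1(g_H,L)$ is connected, these values form an interval containing $0$. Thus, for large $H$,
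\[
\alpha(z)\le2A(2H+1)^{A+1}<\tfrac12(2^H-1).
\]
There are $2^H-1$ triangles, so the claim follows.

Fix such an $H$. The surfaces $(W_i,\sigma)$ are all isometric to one surface, which depends only on $H$ and is bi-Lipschitz to a convex polygon. On each of them, $|h_z|$ vanishes on half of a triangle. By the Poincar\'e inequality for functions of bounded variation, $\int_{W_i}|h_z|$ is at most a constant $C_H$ times the variation of $|h_z|$ in $W_i^\circ$. Summing over $i$ in \eqref{eq:average} proves the lemma with $L'=(1+C_H)L$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Apply Lemma~\ref{lem:diameter} to $6^nL$ to get $H$ and $L'$. Apply Lemma~\ref{lem:volume} to $L'$ and $\delta$ to get $g$ and $\kappa$. By \eqref{eq:diam}, the metric $g_H/36$ has diameter and volume at most $1$. Also $\Rch_k(g_H/36,L)\subset\Rch_k(g_H,6^nL)$, and $\psi_\#$ maps this set into $\Rch_k(g,L')$. So the metric $g_H/36$ and the map $\varphi=\kappa\circ\psi$ have the required property.
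\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta$ from Lemma~\ref{lem:small}, and apply Proposition~\ref{prop:key} to $2L$ and $\delta$. Suppose that the values of $f:P\to\Cyc_k(M;G)$ have $g$-mass at most $L$. Fix $x_0\in P$ and put $f_0=f-f(x_0)$. Since $P$ is connected, $f_0$ takes values in $\Rch_k(g,2L)$. By Lemma~\ref{lem:small}, $\varphi_\#f_0$ is null-homotopic.

Let $\varphi_t$ be a Lipschitz homotopy from the identity to $\varphi$. By the homotopy formula, $\Fill(\varphi_{t\#}z-\varphi_{t'\#}z)$ is at most a constant times $|t-t'|\M(z)$. So $\varphi_{t\#}f_0$ is a homotopy from $f_0$ to $\varphi_\#f_0$. Hence $f_0$ and $f$ are null-homotopic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
Take the metric of Theorem~\ref{thm:main} for $L+1$. The group structure of $S^3$ identifies $(\Lambda M,\Lambda^0M)$ with $S^3\times(\Omega S^3,*)$. So the integral homology of this pair is free, and its rational cohomology is the ideal generated by $\xi$ in $H^*(S^3;\mathbb Q)[\xi]$. Here $\xi$ has degree $2$, and its value on a relative $2$-cycle of loops is the degree of the $3$-cycle that they sweep out.

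Suppose that all loops $f(x)$ have length at most $L$. Replace them by inscribed geodesic polygons, and approximate the vertices by Lipschitz functions of $x$ that coincide on $X_0$. After this homotopy of pairs, the map $X\times S^1\to M$ is Lipschitz and all loops have length at most $L+1$. The loops define a continuous map $\bar f:X/X_0\to\Cyc_1(M;\Z)$. Almgren's gluing construction assigns to a small simplex $\tau$ of $X$ the image of $\tau\times S^1$, so $f^*\xi=\pm\bar f^*\iota$ rationally.

By Theorem~\ref{thm:main}, $\bar f$ is null-homotopic on each component. Thus $f^*\xi=0$, and $f^*$ vanishes on the whole ideal. Since the homology of the target is free, $f_*$ vanishes on integral homology.
\end{proof}

\section{Fibers of Continuous Maps}

The fibers of a continuous map need not be rectifiable, so Theorem~\ref{thm:main} does not apply to them directly. We will replace them by a discrete family of cycles and then fill that family one simplex at a time, following the method of \cite[Appendix~1]{Gro} and \cite{Gu07}. In this section $G=\Z_2$.

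Fix the cubical grid of side $s$ in $\R^N$. A chain is \emph{cubical} if it is a sum of faces of this grid. For a bounded set $S$, let $|S|_j$ be the infimum of $\sum r_i^j$ over finite covers of $S$ by open balls of radii $r_i\le s$. For a chain $c$, let $|c|_j$ be this quantity for its support. We need the Federer--Fleming deformation with mass replaced by this content. This variant is known (compare \cite{You}), and we include the proof.

\begin{lemma}\label{lem:deform}
Let $c$ be a Lipschitz $j$-chain in $\R^N$, with $1\le j<N$, whose boundary is cubical. There are a cubical $j$-chain $c'$ and a Lipschitz $(j+1)$-chain $y$, both within $Cs$ of the support of $c$, such that
\[
c'=c+\partial y,\qquad \M(c')\le C|c|_j,\qquad |y|_{j+1}\le Cs|c|_j .
\]
Here $C$ depends only on $N$.
\end{lemma}

\begin{proof}
For $i=N,\dots,j+1$ in turn, push the chain out of each $i$-face $F$ by radial projection from a point $x$ in the middle half of $F$. The support of the chain has measure zero in $F$, so almost every $x$ avoids it. These projections fix $\partial c$.

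Take a nearly optimal cover of the support, and a ball of the cover with center $x'$ and radius $r$ that meets $F$. Put $r'=\min(s,sr/|x-x'|)$, so that $r\le Cr'$. The part of the ball in $F$ projects to a set of diameter at most $Cr'$. Its track under the straight line homotopy lies within $Cr'$ of a segment of length $Cs$, so the track has $(j+1)$-content at most $Cs(r')^j$. Since $j<i$, the average of $(r')^j$ over $x$ is at most $Cr^j$. Each ball meets boundedly many faces. So, for suitable centers $x$, each stage multiplies the $j$-content by at most $C$ and has a track of $(j+1)$-content at most $Cs|c|_j$.

The final chain $c'$ lies in the $j$-skeleton and has cubical boundary, so it is cubical by the constancy theorem. A ball of radius $r\le s$ meets the $j$-skeleton in volume at most $Cr^j$. Hence $\M(c')\le C|c'|_j\le C|c|_j$.
\end{proof}

\begin{lemma}\label{lem:discrete}
There is a constant $C_n$ with the following property. Let $g$ be a metric on $M$, put $d=n-k$, and let $f:M\to\R^d$ be a continuous map whose fibers have $k$-dimensional Hausdorff measure at most $L$. For every $\varepsilon>0$ there are a triangulation of $S^d$ and a $(k+\dim\tau)$-chain $A(\tau)$ in $M$ for each simplex $\tau$, such that:
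\begin{enumerate}
\item $\partial A(\tau)=A(\partial\tau)$, and the sum of $A(\tau)$ over the $d$-simplices is $[M]$;
\item $\M_g(A(\tau))\le C_nL$ for every vertex $\tau$, and $A(\tau)=0$ for some vertex;
\item $\M_g(A(\tau))<\varepsilon$ whenever $\dim\tau\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Nash's theorem, embed $(M,g)$ isometrically in $\R^N$, with $N$ depending only on $n$. In this proof $C$ depends only on $n$. Let $s$ be small, and regard $f$ as a map to $S^d=\R^d\cup\{\infty\}$.

Each fiber is compact, so it has an open neighborhood of $k$-content at most $CL$. Hence $S^d$ is covered by open sets $V$ with $|f^{-1}(V)|_k\le CL$. Using a Lebesgue number of this cover, choose a smooth approximation $f'$ of $f$ and a fine smooth triangulation of $S^d$ transverse to $f'$, such that each $f'^{-1}(\tau)$ lies in some $f^{-1}(V)$. We may assume that some vertex is outside the image of $f'$.

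The chains $Z(\tau)=f'^{-1}(\tau)$ satisfy (1). For $j=\dim\tau$ they also satisfy $|Z(\tau)|_{k+j}\le CLs^j$. By induction on $j$, we define cubical chains $A_0(\tau)$ and Lipschitz chains $Y(\tau)$ with
\[
A_0(\tau)=Z(\tau)+Y(\partial\tau)+\partial Y(\tau),\qquad \M(A_0(\tau))\le CLs^j,\qquad |Y(\tau)|_{k+j+1}\le CLs^{j+1}.
\]
Indeed, by the inductive hypothesis $Z(\tau)+Y(\partial\tau)$ has $(k+j)$-content at most $CLs^j$, and its boundary is the cubical chain $A_0(\partial\tau)$. So Lemma~\ref{lem:deform} applies to it.

All these chains lie within $Cs$ of $M$. For small $s$, the nearest point projection to $M$ is defined and locally $2$-Lipschitz there. Let $A(\tau)$ be the projection of $A_0(\tau)$. The sum of $A_0(\tau)$ over the $d$-simplices is $[M]+\partial\sum Y(\tau)$. This projects to $[M]$, since $(n+1)$-chains in $M$ vanish. Thus (1) and (2) hold, and (3) holds when $s$ is small.
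\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
Apply Proposition~\ref{prop:key} to $L^*=\max(2,C_n)L$ and a small $\delta$ depending only on $(M,g_0)$. We take $\delta$ small enough for Lemma~\ref{lem:small} and for the uses of (F2) below. The resulting metric $g$ satisfies Theorem~\ref{thm:main}. Suppose that all fibers of some continuous map $M\to\R^{n-k}$ have measure at most $L$.

Let $\Cyc^*$ be the compact set of $k$-cycles of $g$-mass at most $L^*$. In a compact Hausdorff space, a connected component is the intersection of the open and closed sets that contain it. So there is an open and closed set $O\subset\Cyc^*$ with
\[
\Rch_k(g,L^*)\subset O\subset\{z:\Fill(\varphi_\#z)<\delta\}.
\]
By compactness, $O$ is at positive flat distance from $\Cyc^*\setminus O$.

Apply Lemma~\ref{lem:discrete} with $\varepsilon$ small. The cycles at the vertices lie in $\Cyc^*$, and one of them is $0$. Cycles at adjacent vertices differ by the boundary of a chain of $g$-mass less than $\varepsilon$. So all of them lie in $O$. Hence $\Fill(\varphi_\#A(\tau))<\delta$ for every vertex $\tau$. For small $\varepsilon$ we also have $\M(\varphi_\#A(\tau))<\delta$ for all other simplices.

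By induction on $\dim\tau$, we now choose chains $D(\tau)$ of mass at most $C\delta$, where $C$ depends only on $(M,g_0)$, such that
\[
\partial D(\tau)=\varphi_\#A(\tau)+D(\partial\tau).
\]
For vertices we have just seen that this is possible. For higher simplices the right side is a cycle of mass at most $C\delta$, and (F2) applies. When $\dim\tau=n-k$, the right side is an $n$-cycle of small mass, so it is zero. Summing over these simplices, the terms $D(\partial\tau)$ cancel and we get $\varphi_\#[M]=0$. This is impossible, because $\varphi$ is homotopic to the identity.
\end{proof}

\end{document}
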